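# Dynamic Kernelization for Vertex Cuts in General Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Bertram, Haun, Jensen, and Korhonen showed how to maintain linear kernels under edge updates in graphs that exclude a topological minor. We give a dynamic linear kernel for cut problems that makes no assumption on the graph.

Fix an integer $c$ and a real $\varepsilon>0$. Our deterministic data structure stores an arbitrary $n$-vertex graph $G$ and a set $T$ of terminals. Edges and terminals can be inserted and deleted in $O(n^\varepsilon)$ amortized time. It maintains a graph of size $O_c(|T|+1)$ that preserves every minimum vertex multicut of size at most $c$ between terminals.

As a consequence, we obtain fully dynamic $c$-vertex-connectivity, both pairwise and global, with $O(n^\varepsilon)$ amortized time per operation. To the best of our knowledge, no sublinear bound was known on general graphs for any $c\ge 3$. We obtain the same bound for connectivity queries under $c$ vertex failures in a fully dynamic graph, and for maintaining an odd cycle transversal of bounded size.

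## 1 Introduction

A kernel is a small instance that can stand in for a large one. A dynamic kernel must keep doing so while the large instance changes. Bertram, Haun, Jensen, and Korhonen [BHJK25] gave dynamic linear kernels for many problems on topological-minor-free graphs. Their algorithm replaces *protrusions*, which are subgraphs of bounded treewidth and bounded boundary, by small gadgets. They also raise the prospect of going beyond these graph classes.

Protrusion replacement alone cannot get far on general graphs, since a graph need not have any large protrusion. In this paper we replace subgraphs of arbitrary treewidth and arbitrary boundary size, for problems about small vertex cuts. We begin with the most familiar consequence. We write $|G|=|V(G)|+|E(G)|$.

**Theorem 1.1.** *For every fixed $c\ge1$ and $\varepsilon>0$, there is a deterministic data structure that is initialized with a graph $G$ on $n>c$ vertices in $O(|G|^{1+\varepsilon})$ time. It supports edge insertions, edge deletions, and the following queries, each in $O(n^\varepsilon)$ amortized time.*

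1. *Given distinct $u,v$, return the maximum number of internally vertex-disjoint $u$–$v$ paths, or report that it is at least $c$. In the first case, if $u,v$ are non-adjacent, also return a minimum separator.*
2. *Given $u,v$ and a set $F$ of at most $c$ other vertices, decide whether $u$ and $v$ are connected in $G-F$.*
3. *Decide whether $G$ is $c$-vertex-connected. If it is not, return a separator with fewer than $c$ vertices.*

**Dynamic connectivity.** Connectivity and biconnectivity can be maintained in polylogarithmic amortized time [HLT01, HNRS25]. For edge cuts, Jin and Sun [JS21] handled every constant $c$, and even $c=(\log n)^{o(1)}$, in $n^{o(1)}$ worst-case time.

Much less is known for vertex cuts. Eppstein, Galil, Italiano, and Nissenzweig [EGIN97] obtained update time $O(n)$ for $c=3$ and $O(n\alpha(n))$ for $c=4$. For larger constants one can rerun a linear-time static algorithm [Kor25] on a sparse certificate. We know of no earlier sublinear bound on general graphs for any $c\ge3$. Logarithmic time is known for $c=3$ when all updates are given in advance [PSS19]. Queries of the second type have been studied for static graphs [DP20, LS22].

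**Our contribution.** A *request* is a pair of vertices $u,v$, possibly equal. A *multicut* for a set $\mathcal R$ of requests is a vertex set that meets every $u$–$v$ path for every request $u,v$ in $\mathcal R$. It may contain endpoints of requests, and a request $u,u$ forces it to contain $u$.

A graph $K$ is a *$c$-kernel* of $(G,T)$ if $T\subseteq V(K)$ and the following hold for every set $\mathcal R$ of requests between vertices of $T$.

- **(K1)** If $X$ is a multicut for $\mathcal R$ in $K$ and $|X|\le c$, then $X\cap V(G)$ is a multicut for $\mathcal R$ in $G$.
- **(K2)** If $G$ has a multicut for $\mathcal R$ of size $k\le c$, then $K$ has one of size at most $k$.

Thus one graph $K$ serves for all minimum cut, multiway cut, and multicut instances on $T$ with solution size at most $c$. Optimal solutions of $K$ lift to $G$. Our main theorem is the following.

**Theorem 1.2.** *For every fixed $c\ge1$ and $\varepsilon>0$, there is a deterministic data structure that is initialized with an $n$-vertex graph $G$ and a set $T\subseteq V(G)$ in $O(|G|^{1+\varepsilon})$ time. It supports insertions and deletions of edges and of terminals in $O(n^\varepsilon)$ amortized time. It explicitly maintains a $c$-kernel $K$ of $(G,T)$ with $|K|=O_c(|T|+1)$.*

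Static kernels of this kind are known as mimicking networks or cut sparsifiers. They have been constructed for vertex cuts [KW20, SY22], for bounded edge cuts [CDK+21], and for edge multicuts [Wah22]. Theorem 1.2 does not subsume the results of [BHJK25]. They treat other problems, and on their graph classes they achieve logarithmic update time and constantly many changes to the kernel.

**Applications to parameterized problems.** Theorem 1.2 also makes iterative compression available in dynamic graphs, when the compression step is a cut computation. We give one example. An *odd cycle transversal* is a vertex set whose removal leaves a bipartite graph.

**Theorem 1.3.** *For every fixed $k$ and $\varepsilon>0$, there is a deterministic data structure that maintains an odd cycle transversal of size at most $k$, or reports that none exists. It is initialized in $O(|G|^{1+\varepsilon})$ time and supports edge insertions and deletions in $O(n^\varepsilon)$ amortized time.*

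**Our techniques.** From [BHJK25] and [KPS24] we take the idea of keeping an edge partition into well-linked sets and repairing it by a local search for "chips". Bounding the number of well-linked sets by a potential function appears in these works and in [CDK+21]. Stacking sparsifiers built on expanders is the strategy of [NSW17, JS21]. Unbreakability comes from [KT11, CCH+16].

The main new difficulty is caused by vertices of high degree. Such a vertex can lie on the boundary of many parts, and every occurrence costs space in the kernel. We overcome it in two steps.

1. We show that it suffices to repair local violations of well-linkedness, provided that each part is unbreakable *in the whole graph*. A part need not be an expander, or even be connected.
2. We maintain an unbreakable partition under edge deletions whose total boundary is small *counted with multiplicity*.

**Organization of the paper.** Section 2 outlines the proof and Section 3 lists the tools we use. Section 4 shows when an edge partition gives a kernel, and Section 5 gives the local search. Section 6 maintains unbreakability. We prove Theorem 1.2 in Section 7, and Theorems 1.1 and 1.3 in Section 8.

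## 2 Overview

We partition the edges into parts and replace each part by a gadget that joins its boundary vertices and cannot be cut. This gives a kernel if every small cut can be moved out of the interior of every part at no extra cost.

Suppose that a small cut cannot be moved out of a part. If the part is unbreakable, then only one component left by the cut contains many of its edges. The obstruction is therefore a small configuration, which we call a chip. We mark all high-degree vertices as boundary in advance, so that a local search can find chips. Splitting off a chip decreases a potential, and each update increases this potential by only a constant.

To keep the parts unbreakable, we maintain a second partition into clusters. In each cluster we embed an expander. Edges that lose their connection to the expander are reattached in batches by a flow computation. If the flow is infeasible, it reveals a sparse cut, which we split off. Each batch starts with fresh vertex capacities, so each split pays for its entire boundary, including vertices that were on a boundary before.

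This shrinks the graph by a factor of about $D$, a small power of its size. One update may take polynomial time, with a small exponent, but it causes only $O(\log n)$ changes to the smaller graph on average. We apply the construction to its own output a constant number of times. The polynomial costs add up over the levels, and only the logarithmic factors multiply.

## 3 Preliminaries

### 3.1 Graphs and parameters

Graphs are simple and undirected, and logarithms are binary. For a set $P$ of edges, $V(P)$ is the set of their endpoints and $G[P]$ is the graph they form. For a vertex set $L$, we write $N_G(L)$ for its neighbors outside $L$, and $N_P(L)$ for its neighbors outside $L$ in $G[P]$. Sets and adjacency lists are stored in balanced search trees.

Isolated non-terminal vertices are ignored. Auxiliary vertices always receive fresh names, so a $c$-kernel of a $c$-kernel is again a $c$-kernel.

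Sections 4–7 use a small constant $\eta>0$, chosen at the end of Section 7, and an upper bound $N$ on the number of edges and terminals. Set
$$h=\lceil 2/\eta\rceil,\qquad \theta=\lceil N^{1/h}\rceil,\qquad \rho=\lceil N^\eta\rceil,\qquad D=\lceil N^\delta\rceil .$$
The constant $\delta>0$ is so small that each factor $D^{O(h)}$ below is at most $N^{\eta/4}$. The constants in these exponents are absolute. We assume that $N$ exceeds a constant depending on $c$ and $\eta$, so that $D$ dominates all constant, polylogarithmic, and $N^{o(1)}$ factors.

A set $Q\subseteq E(G)$ is *unbreakable in $G$* if, for every $L\subseteq V(G)$ with $|N_G(L)|\le c$, either at most $\rho$ edges of $Q$ are incident with $L$, or at most $\rho$ edges of $Q$ are not. Sets of at most $\rho$ edges are unbreakable. Unbreakability is preserved by passing to a subset of $Q$ and by adding edges to $G$.

### 3.2 Flows and expanders

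The *volume* of a set of nodes is the sum of their degrees. A connected graph is a *$\phi$-expander* if, for every bipartition of its nodes, the number of crossing edges is at least $\phi$ times the smaller volume. We use three published results.

**Theorem 3.1** ([BCK+23]). *In a directed network with $s$ arcs and integer capacities at most $U$, an integral maximum flow and a minimum cut can be computed deterministically in time $s^{1+o(1)}\log(2U)$.*

**Theorem 3.2** (Cut-matching game [KKOV07, CGL+20]). *For every fixed $\xi>0$, there is a deterministic algorithm for the following game on an even number $q$ of nodes. In each of $O(\log q)$ rounds, it names two disjoint node sets of equal size and receives an arbitrary perfect matching between them. At the end, the union of the matchings, with parallel edges merged, is a $1/(\log q)^{O_\xi(1)}$-expander. The total running time is $O(q^{1+\xi})$.*

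**Theorem 3.3** (Expander pruning [SW19]). *Let a $\phi$-expander $W$ undergo $k\le\phi|E(W)|/10$ online edge deletions. A deterministic algorithm with total time $O(k\phi^{-2}\log|W|)$ maintains a growing set of pruned nodes with the following properties after $i$ deletions.*

- *The pruned nodes have volume at most $8i/\phi$ in $W$.*
- *For every bipartition of the unpruned nodes, the number of remaining edges that cross it is at least $\phi/6$ times the smaller volume in the remaining graph.*

## 4 Existence of chips

A *marked partition* of $G$ consists of a partition $\mathcal P$ of $E(G)$ into *parts* and a set $Z\supseteq T$ of *marked* vertices. Every unmarked vertex must belong to $V(P)$ for at most one part $P$. We allow empty parts. The *boundary* of $P$ is $\partial P=V(P)\cap Z$.

The graph $K(\mathcal P,Z)$ has the vertices $Z$ and, for each part $P$ with nonempty boundary, a *gadget* of $c+1$ new vertices, each adjacent to all of $\partial P$.

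### 4.1 Safe parts

A part $P$ is *safe* if, for every $X\subseteq V(G)$ with $|X|\le c$, there is a set $S_P\subseteq\partial P$ such that

- $|S_P|\le|(X\cap V(P))\setminus Z|$, and
- all vertices of $\partial P\setminus(X\cup S_P)$ lie in the same component of $G-X$.

**Lemma 4.1.** *If every part is safe, then $K=K(\mathcal P,Z)$ is a $c$-kernel of $(G,T)$.*

*Proof.* For (K1), let $X\subseteq V(K)$ have size at most $c$, and consider a path between terminals in $G$ that avoids $X$. The subpath between two consecutive marked vertices lies in one part. The gadget of that part has a vertex outside $X$, so we can replace the subpath by two edges of $K-X$. Hence the terminals are connected in $K-X$.

For (K2), let $X$ be a multicut in $G$ of size at most $c$, and put $X'=(X\cap Z)\cup\bigcup_P S_P$. Each unmarked vertex lies in at most one part, so $|X'|\le|X|$. The neighbors of any gadget in $K-X'$ lie in one component of $G-X$. Thus terminals that are connected in $K-X'$ are connected in $G-X$, and $X'$ is a multicut in $K$. ∎

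A *fragment* of $P$ is a set $C\subseteq V(P)$ that is connected in $G[P]$, contains a marked vertex, is incident with at most $\rho$ edges of $P$, and satisfies $|N_P(C)|\le c$. In particular, $|C|\le\rho+1$.

A *chip* of $P$ is a nonempty family of at most $c+1$ fragments, pairwise disjoint and non-adjacent in $G[P]$, whose union $L$ satisfies the following conditions.

- **(C1)** $|N_P(L)|\le c$.
- **(C2)** $|L\cap Z|>|N_P(L)\setminus Z|$.
- **(C3)** $|C\cap Z|+|N_P(C)|<|\partial P|$ for every fragment $C$ in the family.
- **(C4)** The family is connected under the relation of having a common unmarked neighbor in $G[P]$.

**Lemma 4.2.** *If $P$ is unbreakable in $G$ and has no chip, then $P$ is safe.*

*Proof.* Suppose that $X$ shows that $P$ is not safe. Let $x=|(X\cap V(P))\setminus Z|$ and $y=|X\cap\partial P|$. Then $\partial P\setminus X$ is nonempty, and every component of $G-X$ misses more than $x$ of its vertices.

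By unbreakability, at most one component of $G-X$ is incident with more than $\rho$ edges of $P$. Let $C^*$ be this component, or an arbitrary component if there is none. Choose $x+1$ vertices of $\partial P\setminus(X\cup C^*)$, and take the components of $G[P]-X$ that contain them. These are at most $c+1$ disjoint, non-adjacent fragments with all their neighbors in $X$. They satisfy (C1) and (C2).

Each of these fragments $C$ lies in one component of $G-X$. Therefore
$$|\partial P|>|C\cap Z|+x+y\ge|C\cap Z|+|N_P(C)|,$$
which is (C3).

Finally, divide the family into its connected groups under the relation in (C4). Both sides of (C2) are sums over these groups. Some group therefore satisfies (C2), and that group is a chip. ∎

### 4.2 Splitting off a chip

To *split off* a chip, we mark $N_P(L)$. Then, for each of its fragments $C$, we move the edges of $P$ incident with $C$ into a new part. Every new part has at most $\rho$ edges, and the result is a marked partition.

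Let $\lambda_0=c(c+2)+2$ and $B=(c+3)^{\lambda_0}$. Define
$$f(0)=0,\qquad f(\lambda)=(c+3)^\lambda\ \text{ for }1\le\lambda\le\lambda_0,\qquad f(\lambda)=B(\lambda-\lambda_0+1)\ \text{ for }\lambda\ge\lambda_0 .$$
The increments of $f$ are nondecreasing and lie between $1$ and $B$. Hence $f(\lambda)\ge\lambda$ and $f(\lambda)+f(\lambda')\le f(\lambda+\lambda')$. The *potential* of a marked partition is $\Phi=\sum_P f(|\partial P|)$.

**Lemma 4.3.** *Marking a vertex increases $\Phi$ by at most $B$. Dividing a part into two parts that share $j$ vertices, all marked, increases $\Phi$ by at most $Bj$. Splitting off a chip decreases $\Phi$ by at least $1$.*

*Proof.* The first two claims follow from the properties of $f$ just stated.

For the third, let $\lambda=|\partial P|\ge1$ before the split. The newly marked vertices lie in no other part. The part $P$ is replaced by at most $c+2$ parts, with boundary sizes $\lambda_i$. The part made from a fragment $C$ has boundary size $|C\cap Z|+|N_P(C)|$. What remains of $P$ has boundary size at most $\lambda-|L\cap Z|+|N_P(L)\setminus Z|$. Here $Z$ denotes the marked set before the split. By (C1)–(C3),
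$$\lambda_i<\lambda\ \text{ for all }i,\qquad \sum_i\lambda_i\le\lambda+c(c+2).$$

If $\lambda\le\lambda_0$, then $\sum_i f(\lambda_i)\le(c+2)(c+3)^{\lambda-1}\le f(\lambda)-1$.

Now let $\lambda>\lambda_0$. The parts with $\lambda_i<\lambda_0$ contribute at most $(c+2)(c+3)^{\lambda_0-1}\le B-1$ in total. For the other parts we claim that $\sum(\lambda_i-\lambda_0+1)\le\lambda-\lambda_0$. If there is at most one such part, this follows from $\lambda_i<\lambda$. If there are at least two, the sum is at most $\lambda+c(c+2)-2(\lambda_0-1)=\lambda-\lambda_0$. These parts thus contribute at most $f(\lambda)-B$, and the total is at most $f(\lambda)-1$. ∎

## 5 Dynamic local search

We modify a marked partition by the following operations.

- $\mathsf{Mark}(v)$ marks the vertex $v$.
- $\mathsf{Detach}(P,F)$ moves a given set $F\subseteq P$ into a new part. It requires that $V(F)\cap V(P\setminus F)$ is marked. The remainder keeps the name $P$.
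- $\mathsf{Add}(e)$ and $\mathsf{Remove}(e)$ create and discard a part consisting of one edge $e$ with both endpoints marked.
- $\mathsf{FindChip}$ returns a chip of some part, or reports that there is none.

**Lemma 5.1.** *Suppose that unmarked vertices always have degree at most $D$. Starting from a marked partition with $m$ edges, any sequence of $k$ operations can be performed in time $(m+k+\sum|F|)\,\rho^{O(c^2)}$, where the sum is over all detached sets.*

*Proof.* We first show how to decide, in time $\rho^{O(c^2)}$, whether a given vertex $u$ lies in a chip of a given part $P$.

The fragments containing $u$ can be listed by a standard branching procedure. Grow a connected set from $u$. At each step, pick an undecided neighbor of the set and either include it or exclude it. Abandon the branch if more than $c$ vertices are excluded or if the set is incident with more than $\rho$ edges. A branch has at most $\rho+1$ inclusions and $c+1$ exclusions, so this takes $\rho^{O(c)}$ time.

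By (C4), the fragments of a chip containing $u$ can be ordered so that the first contains $u$ and each later one shares an unmarked neighbor with an earlier one. By (C1) and the degree bound, there are at most $cD$ choices for a starting vertex of the next fragment. We can therefore list and test all candidates in time $\rho^{O(c^2)}$.

We keep a queue of pairs $(P,u)$ with the following invariant: *every chip of every part $P$ contains a vertex $u$ such that $(P,u)$ is in the queue.* Whenever a part is created, including at initialization, we enqueue all its vertices.

After $\mathsf{Detach}(P,F)$, we also enqueue $(P,u)$ for all $u\in V(F)\cap V(P\setminus F)$. A chip of the remainder that contains none of these vertices was a chip before. Indeed, its incident edges are unchanged and $|\partial P|$ has not increased.

After marking a previously unmarked $v\in V(P)$, we enqueue $v$ and its at most $D$ neighbors. If now $|\partial P|\le\rho+c+2$, we also enqueue all of $\partial P$. Consider a new chip with union $L$. If $v\in L\cup N_P(L)$, then a vertex of $L$ was enqueued. Otherwise only (C3) can have failed before. In that case $|\partial P|$ was at most $\rho+1+c$, so the marked vertices of $L$ were enqueued.

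$\mathsf{FindChip}$ examines the first pair $(P,u)$ in the queue. If $u$ lies in a chip of $P$, it returns the chip. Otherwise it discards the pair and continues. When the queue is empty, there is no chip. The number of searches is $O(m+k\rho+\sum|F|)$. ∎

## 6 Maintaining unbreakable clusters

A *split* divides an edge set $Q$ into $F$ and $Q\setminus F$, where $|F|\le|Q\setminus F|$. Its *cost* is $|V(F)\cap V(Q\setminus F)|$. It is *sparse* if its cost is at most $|F|/D^2$.

**Lemma 6.1.** *There is a deterministic data structure that is initialized with a graph $G$ with $m\le N$ edges and supports edge deletions. It maintains a partition of $E(G)$ into clusters. Starting from the single cluster $E(G)$, the partition changes only by deletions and by splits, each reported through its smaller side $F$. Moreover:*

1. *After initialization and after each deletion, every cluster is unbreakable in $G$.*
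2. *Over all splits, $\sum|F|\le m\log m$, and the total cost is at most $m/D$.*
3. *The total running time is $O(m\rho)$.*

All our splits will be sparse. This gives the second item: an edge is on the smaller side at most $\log m$ times, so the total cost is at most $m\log m/D^2\le m/D$.

### 6.1 Embedding an expander

The *incidence graph* of $Q$ is the bipartite graph between $V(Q)$ and $Q$. A *link* is a path in it between two distinct edges of $Q$. The *congestion* of a family of links is the largest number of them that contain a common vertex of $G$. We use two simple facts.

- An edge lies on at most twice as many links as the congestion, since each such link contains one of its endpoints.
- A link from an edge incident with $L$ to an edge not incident with $L$ contains a vertex of $N_G(L)$. It is the vertex preceding the first edge that is not incident with $L$.

We compute flows in incidence graphs, with finite capacities only on the vertices of $G$ and on the source and sink arcs that we specify. Let $F$ be the set of edges on the source side of a minimum cut, and let $X$ be the set of vertices that it cuts. Then $X$ contains every vertex shared by $F$ and an edge of the network outside $F$.

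With vertex capacities $D^{O(1)}$ and $q$ edges, the total length of the flow paths is $qD^{O(1)}$. By Theorem 3.1, we can compute and decompose the flow within this time.

**Lemma 6.2.** *Given a cluster $Q$ with $q>\rho$ edges, in time $qD^{O(1)}$ we can find one of the following.*

- *A sparse split with more than $q/D^4$ edges on each side.*
- *A $1/D$-expander $W$ whose nodes are all but at most one of the edges of $Q$. All but at most $q/D^3$ edges of $W$ come with a link in $Q$ joining their ends, and these links have congestion at most $D^7$.*

*Proof.* Leave out one edge if $q$ is odd, and play the game of Theorem 3.2 with $\xi=\delta/2$. It has at most $D$ rounds. When it names sets $A$ and $A'$, compute a maximum flow in the incidence graph of $Q$. Each edge of $A$ has a source arc of capacity one, each edge of $A'$ has a sink arc of capacity one, and each vertex has capacity $D^6$.

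If the flow has value at least $|A|-q/D^4$, its paths match all but at most $q/D^4$ edges of $A$ by links. Complete the matching arbitrarily. If this happens in every round, we obtain the second outcome.

Otherwise a minimum cut satisfies
$$|A\setminus F|+|A'\cap F|+D^6|X|<|A|-q/D^4 .$$
Since $|A|=|A'|$, both $|A\cap F|$ and $|A'\setminus F|$ exceed $q/D^4$. Also $|X|<q/D^6$. Thus $F$ and $Q\setminus F$, in some order, form a sparse split. ∎

### 6.2 Epochs

A cluster with at most $\rho$ edges needs no maintenance. To *start* a larger cluster, apply Lemma 6.2. If it returns a split, perform it and start both sides. Otherwise an *epoch* of the cluster begins.

Let $Q_0$ be the cluster at the beginning of the epoch, let $q=|Q_0|$, and let $Q\subseteq Q_0$ be the current cluster. The epoch is informed of every deletion in $Q_0$, even if the deleted edge has moved to another cluster. Links may continue to use edges that have moved to other clusters. This is allowed because we need unbreakability only in $G$.

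**The core.** We remove an edge of $W$ if it has no link or if its link contains a deleted edge. We pass these removals to Theorem 3.3. If their number would exceed $q/D^2$, we end the epoch and start the current cluster again. One deletion causes at most $2D^7$ removals, so an epoch ends only after at least $q/D^{10}$ deletions in $Q_0$.

The *core* $M_0$ consists of the nodes of $W$ that are neither pruned nor ends of removed edges. It only shrinks, and it contains no deleted edge. Also,
$$|Q_0\setminus M_0|\le 8q/D+2q/D^2+1\le q/2. \tag{6.1}$$

**The levels.** We partition $Q\setminus M_0$ into *levels* $M_1,\dots,M_h$. Each edge of $M_i$ has a link to a *parent* in $M_0\cup\dots\cup M_{i-1}$, and the links of each level have congestion at most $D^2$. An edge therefore has at most $2D^2$ children in each level. Counting itself, it has at most $(2D^2+1)^h\le D^{3h}$ descendants.

After a deletion, an edge of $Q$ becomes *loose* if it has just left the core, if its link contains the deleted edge, or if it is a descendant of an edge of either kind. We remove loose edges from their levels and assign them level $h+1$. At the beginning of the epoch, all of $Q_0\setminus M_0$ is loose.

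**Reattaching loose edges.** If there are loose edges, choose the largest $i\in\{1,\dots,h\}$ such that the *batch*
$$M=\{e\in Q: e\text{ has level at least }i\}$$
has size at most $\theta^{h-i+1}$. The value $i=1$ always qualifies. Discard the links of all edges in $M$.

Compute a maximum flow in the incidence graph of $M$. Every edge has a source arc of capacity one, and every vertex has capacity $D^2$. Each vertex that is also incident with $Q\setminus M$ is joined to the sink, and flow into the sink counts against its capacity. A minimum cut gives $F\subseteq M$ and $X$ with
$$|M\setminus F|+D^2|X|\le|M|,\qquad V(F)\cap V(Q\setminus F)\subseteq X .$$
Thus $|X|\le|F|/D^2$. By (6.1), $|F|\le q/2\le|M_0|\le|Q\setminus F|$. If $F$ is nonempty, we perform this sparse split and start the new cluster $F$. The epoch continues with the cluster $Q\setminus F$.

Every edge of $M\setminus F$ sends one unit of flow to a vertex incident with $Q\setminus M$. Extend its flow path by an edge of $Q\setminus M$, which becomes its parent, and assign it level $i$. All links of level $i$ come from this one flow, so their congestion is at most $D^2$. No edge outside $M$ had its parent in $M$. Hence the level structure is restored.

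### 6.3 Proof of Lemma 6.1

**Unbreakability.** Let $|N_G(L)|\le c$. Color an edge of $Q_0$ red if it is incident with $L$, and blue otherwise. Every link with differently colored ends meets $N_G(L)$. So at most $cD^7$ remaining edges of $W$ have differently colored ends.

By Theorem 3.3, one color has volume at most $6cD^8$ among the unpruned nodes. Call it the rare color. Core nodes have positive degree, so at most $6cD^8$ of them are rare.

Follow the parent pointers from any rare edge of $Q$. We either reach a rare edge of the core or use a link that meets $N_G(L)$. The levels contain at most $chD^2$ such links. The number of rare edges in $Q$ is therefore at most
$$D^{3h}(6cD^8+chD^2)\le\rho .$$

**Time for one epoch.** At most $q$ edges leave the core. There are at most $q$ deletions, and each hits at most $2hD^2$ links of the levels. We find these links by storing with each edge the links that contain it. Including descendants, edges become loose at most $qD^{O(h)}$ times.

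In a batch $M$ for level $i$, at least $|M|/\theta$ edges have level greater than $i$. For $i<h$ this follows from the maximality of $i$. For $i=h$ it holds because some edge is loose and $|M|\le\theta$. Each of these edges moves to a lower level or leaves the cluster. This can happen at most $h+1$ times before the edge becomes loose again. Hence the batches have total size at most $q\theta D^{O(h)}$, and the same expression bounds the running time of the epoch.

**Total time.** It remains to bound the total size of all clusters at the moments when they are started.

The first start has size $m$. The starts caused by a split have total size at most $D^4$ times its smaller side. They contribute at most $D^4m\log m$.

A start caused by the end of an epoch has size at most $D^{10}$ times the number of deletions seen by that epoch. Suppose that two current epochs both see the deletion of $e$. Then $e$ was split off from the cluster of the older epoch, and the initial set of the younger epoch is contained in the set that was split off. By (6.1), the younger epoch has at most half the initial size of the older one. Thus at most $1+\log m$ epochs see each deletion.

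The starts therefore have total size $mD^{O(1)}$. The total running time is $m\theta D^{O(h)}=O(m\rho)$. ∎

## 7 Assembling the main data structure

An *update* is an insertion or deletion of an edge or a terminal. We first handle a limited number of updates.

**Lemma 7.1.** *Let $m\le N$ and $\ell=\lceil m/D\rceil$. There is a deterministic data structure that is initialized with $(G,T)$, where $|E(G)|+|T|\le m$, and supports $\ell$ updates. Let $\tau$ be the initial number of terminals. It maintains a $c$-kernel $K$ of $(G,T)$ such that*

1. *$|K|=O_c(\tau+\ell)$,*
2. *$K$ undergoes $O_c((\tau+\ell)\log N)$ edge insertions and deletions in total, including its construction, and*
3. *the total running time is $m\rho^{O(c^2)}$.*

*Proof.* We maintain a marked partition using Lemma 5.1 and output $K(\mathcal P,Z)$. We run Lemma 6.1 on the graph formed by the initial edges that have never been deleted. Each cluster has a *main part* contained in it, and all other parts have at most $\rho$ edges.

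Initially there is one cluster, whose main part is $E(G)$. We mark the terminals and the at most $2m/D$ vertices of degree greater than $D$. We then handle events as follows.

- To add a terminal, mark it. A removed terminal stays marked.
- To insert an edge, mark its endpoints and add it as a new part.
- To delete an edge, mark its endpoints, detach it from its part, and remove it. If it belongs to a cluster, pass the deletion to Lemma 6.1.
- When a cluster $Q$ splits into $F$ and $Q\setminus F$, mark their common vertices. Detach the edges of $F$ from the main part of $Q$, making them the main part of $F$.

At the end of initialization and of each update, we split off chips until none remains. Unmarked vertices always have degree at most $D$, as Lemma 5.1 requires. Every part is then unbreakable in $G$ and has no chip. By Lemmas 4.1 and 4.2, the output is a $c$-kernel.

**Size.** Initially $\Phi\le B(\tau+2m/D)$. By Lemma 4.3, an update increases $\Phi$ by at most $4B$, and a cluster split increases it by at most $2B$ times its cost. The total cost of the splits is at most $m/D\le\ell$. Therefore both $\Phi$ and the number of chips split off are $O_c(\tau+\ell)$. The number of marked vertices obeys the same bound. Since $\sum_P|\partial P|\le\Phi$, the first item follows.

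**Changes to the kernel.** Call a pair $(P,v)$ with $v\in\partial P$ an *incidence*. View a detach operation as first duplicating the incidences of the shared vertices and then dividing the incidences between the two parts. Incidences are destroyed only by $\mathsf{Remove}$, two at a time. Hence $O_c(\tau+\ell)$ incidences are ever created.

In a detach operation, the side with the larger boundary keeps the old gadget, and the other side receives a new one. If the smaller boundary has size $\lambda$, this changes at most $2(c+1)\lambda$ edges of $K$. To bound the sum of these values, consider
$$\Psi=\sum_P|\partial P|\log|\partial P| .$$
Creating an incidence increases $\Psi$ by $O(\log N)$. Dividing the incidences decreases $\Psi$ by at least $\lambda$, and $\mathsf{Remove}$ does not increase it. This proves the second item.

**Time.** We perform $O_c(m\log N)$ operations of Lemma 5.1. The detached sets have total size $O_c(m\log N+m\rho)$. The third item follows from Lemmas 5.1 and 6.1. ∎

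**Proof of Theorem 1.2.** For $m\le N$, we define an algorithm $\mathcal A(m)$ that handles $m$ updates, starting with no edges and no terminals.

Divide the updates into at most $D$ phases of $\ell=\lceil m/D\rceil$ updates. At the beginning of each phase, initialize Lemma 7.1 on the current instance. Let $\tau$ be the number of terminals at that moment.

- If $\ell=1$ or $\tau\ge2\ell$, output the kernel $K$ of Lemma 7.1. Its size is $O_c(\tau+\ell)$, which is $O_c(|T|+1)$ throughout the phase.
- Otherwise, constructing and maintaining $(K,T)$ takes at most $m'=\lceil C(m/D)\log N\rceil$ updates, where $C$ depends only on $c$. Pass these updates to a fresh copy of $\mathcal A(m')$, and use its output.

By induction, the output is a $c$-kernel of $(G,T)$ of size $O_c(|T|+1)$.

We recurse only when $m>D$, and then $m'\le m/\sqrt D$. The recursion thus has depth at most $2/\delta+1$. Let $t(m)$ be the total running time of $\mathcal A(m)$, including the replacement of the output between phases. Then $t(m)\le D\bigl(m\rho^{O(c^2)}+t(m')\bigr)$, and so
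$$\frac{t(m)}{m}\le D\rho^{O(c^2)}+2C\log N\cdot\frac{t(m')}{m'} .$$
Since the depth is constant, $t(m)\le mN^{O(c^2\eta)}$. Choose $\eta$ so that $t(m)=O(mN^{\varepsilon/2})$.

Finally, divide an arbitrary update sequence into blocks. A block that starts with $|G|=s$ lasts for $s$ updates. We run $\mathcal A(2s)$, first inserting the current edges and terminals. We take $N$ to be $2s$, or a sufficiently large constant if $s$ is small.

A block costs $O(s^{1+\varepsilon/2})$. We charge the first block to initialization. We charge every later block to the updates of the preceding block, which has at least half its length. As $s\le n^2$, the amortized update time is $O(n^\varepsilon)$. ∎

## 8 Dynamic cut problems

### 8.1 Protected vertices

A $c$-kernel allows cuts to contain terminals, whereas a $u$–$v$ separator must avoid $u$ and $v$. A standard color-coding argument bridges this gap.

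**Lemma 8.1.** *With the time bounds of Theorem 1.1, we can answer the following query. Given requests $\mathcal R$ on at most $c$ vertices and a set $U$ of at most $c$ protected vertices, return a minimum multicut disjoint from $U$, or report that none has size at most $c$.*

*Proof.* Let $V(G)=\{1,\dots,n\}$. For each of the first $\lceil c^2\log n\rceil+1$ primes $p$ and each set of at most $c$ residues modulo $p$, let $A$ be the set of vertices with these residues. There are $(\log n)^{O(c)}$ such sets.

For any disjoint $U,X$ of size at most $c$, one of these sets contains $U$ and avoids $X$. Indeed, the product of the differences $|u-x|$ is at most $n^{c^2}$, so one of the primes divides none of them.

Let $G_A$ be obtained by replacing each vertex of $A$ with $c+1$ copies. Each edge and each request is replaced by all corresponding pairs of copies. A multicut of $G$ that avoids $A$ is a multicut of $G_A$. Conversely, a multicut of size at most $c$ in $G_A$ leaves a copy of every vertex of $A$. Its vertices in $V(G)\setminus A$ therefore form a multicut of $G$.

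We maintain Theorem 1.2 for every $G_A$, with parameter $\varepsilon/2$ and no terminals. For a query, consider each $A\supseteq U$. Temporarily make the endpoints of the requests terminals. The kernel has size $O_c(1)$, so we can solve it by brute force and lift the solution using (K1). Return the smallest solution found. ∎

### 8.2 Vertex connectivity

**Proof of Theorem 1.1.** We use Lemma 8.1 with $c+2$ in place of $c$.

For the first query, use the request $u,v$, protect $u$ and $v$, and apply Menger's theorem. If $uv$ is an edge, delete it temporarily and add one to the answer.

For the second query, also include the request $w,w$ for every $w\in F$. The optimum equals $|F|$ exactly when $F$ separates $u$ from $v$.

For the third query, we postpone deletions, much as [EGIS96] postpones insertions for planarity testing. We maintain a $c$-vertex-connected supergraph $H$ of $G$ and the list $E(H)\setminus E(G)$. Initially, $H$ is obtained by making $c$ vertices adjacent to all others. An edge deleted from $G$ stays in $H$ and joins the list. An inserted edge is removed from the list or added to $H$.

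After initialization and after each update, repeatedly take an edge $uv$ from the list. Use the first query to test whether fewer than $c$ vertices separate $u$ from $v$ in $H-uv$.

- If so, they also separate $u$ from $v$ in $G$. Keep $uv$, record the separator, and stop.
- If not, then $H-uv$ is $c$-vertex-connected, because any separator of $H-uv$ with fewer than $c$ vertices would have to separate $u$ from $v$. Delete $uv$ from $H$ and from the list.

If the list becomes empty, then $G=H$ is $c$-vertex-connected. In each round of tests, all but the last shorten the list. So there are $O(cn)$ tests charged to initialization and $O(1)$ amortized tests per update. ∎

### 8.3 Odd cycle transversal

**Proof of Theorem 1.3.** We maintain a spanning subgraph $H$ of $G$, an odd cycle transversal of $H$ of size at most $k$, and the list $E(G)\setminus E(H)$. Initially $H$ has no edges. Inserted edges join the list, and deleted edges leave the list or $H$.

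We repeatedly try to move an edge from the list to $H$. Adding one of its endpoints to the transversal gives a transversal $X$ of the enlarged graph $H$, with $|X|\le k+1$. If $H$ has a transversal of size at most $k$, we adopt it and continue. Otherwise $G$ has none either, so we undo the move and stop. There are $O(1)$ amortized attempts per update or initial edge.

It remains to implement the compression step of Reed, Smith, and Vetta [RSV04] with $O_k(1)$ queries. We maintain Lemma 8.1, with $c=4k+4$, on the double cover $\widetilde H$. Its vertices are the pairs $(v,i)$ with $i\in\{0,1\}$, and $(u,i)$ is adjacent to $(v,1-i)$ whenever $uv\in E(H)$. Write $\widetilde S=S\times\{0,1\}$.

Every odd cycle meets $X$. Hence $S$ is a transversal exactly when $(x,0)$ and $(x,1)$ are disconnected in $\widetilde H-\widetilde S$ for every $x\in X\setminus S$. For $|S|\le k$, we can test this with $k+1$ queries.

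For every $Y\subseteq X$ and every map $g\colon X\setminus Y\to\{0,1\}$, let
$$A=\{(x,g(x)):x\in X\setminus Y\},\qquad A'=\{(x,1-g(x)):x\in X\setminus Y\}.$$
Ask for a minimum set $J$ that contains $\widetilde Y$, avoids $A\cup A'$, and separates $A$ from $A'$. If $|J|\le2k$, test all subsets of size at most $k$ of the projection of $J$ to $V(H)$.

Suppose that $H$ has a transversal $S$ of size at most $k$. Take $Y=S\cap X$, and take $g$ from a proper 2-coloring of $H-S$. Then $\widetilde S$ is feasible, so $|J|\le2k$. We show that one of the tested subsets is a transversal.

Since $H-X$ is bipartite, $\widetilde H-\widetilde X$ consists of two copies of $H-X$ with no edges between them. The automorphism $(v,i)\mapsto(v,1-i)$ exchanges these copies and exchanges $A$ with $A'$. One copy contains at most $(|J|-2|Y|)/2$ vertices of $J$. Let $S'$ be the union of $Y$ and the projection of these vertices, so that $|S'|\le k$.

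Suppose that $\widetilde H-\widetilde{S'}$ contains an $A$–$A'$ path, and take a shortest one. Its inner vertices avoid $\widetilde X$ and thus lie in one copy. By applying the automorphism, we may assume that this is the chosen copy. The path then avoids $J$, a contradiction. So there is no such path, and $S'$ is a transversal. ∎

## 9 Conclusions

We showed that linear kernels for bounded vertex multicuts can be maintained on arbitrary graphs in $O(n^\varepsilon)$ amortized time, and derived the same bound for vertex connectivity and odd cycle transversal.

**Potential improvements.** Our bounds are amortized, both for the running time and for the number of changes to the kernel. We do not obtain worst-case bounds, or the constant number of changes achieved by [BHJK25] on sparse classes. It is also open whether the update time can be made polylogarithmic. The $\Omega(\log n)$ lower bound for dynamic connectivity [PD06] applies to Theorem 1.2.

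**Future applications.** The parameter $c$ enters the kernel size through the factor $B=2^{O(c^2\log c)}$. A dynamic kernel whose size and update time depend polynomially on $c$ would need new ideas. It would also be interesting to know which other algorithms based on unbreakability can be made dynamic using Lemma 6.1.
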